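\documentclass[letterpaper, 11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qu}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\arc}[2]{\mathopen{]}#1,#2\mathclose{[}}

\begin{document}

\title{A converse to the Horowitz--Randol theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: A closed surface of genus at least $2$ carries many pairs of distinct closed curves whose lengths agree in every hyperbolic metric. We determine all path metrics, and all geodesic currents, in which every such pair has equal lengths. They are exactly those whose marked length spectrum is a superposition of those of hyperbolic metrics and measured laminations. As a consequence, a non-positively curved Riemannian metric with this property has constant curvature, and a $q$--differential metric with this property comes from a quadratic differential. The same identities characterize constant curvature among closed oriented negatively curved $3$--manifolds.

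\section{Introduction}
\label{sec:intro}

Let $S$ be a closed oriented surface of genus at least $2$, and let $\mathcal{C}(S)$ be the set of free homotopy classes of essential closed curves on $S$. A \emph{path metric} will always be one that induces the topology of $S$. For a path metric $m$ and $\gamma\in\mathcal{C}(S)$, let $l_m(\gamma)$ be the least length of a representative of $\gamma$. Write $\gamma\equiv_h\gamma'$ if the two curves have the same length in every hyperbolic metric.

Using the trace identities of Horowitz \cite{horowitz}, Randol \cite{randol} showed that $\equiv_h$ has arbitrarily large classes. The simplest of these identities says that
\begin{equation}\label{eq:H}
w(a,b)\equiv_h w(a^{-1},b^{-1})
\end{equation}
for all $a,b\in\pi_1(S)$ and all words $w$. It holds because, for $A,B\in SL_2(\mathbb{C})$, the trace of $w(A,B)$ is a polynomial in the traces of $A$, $B$ and $AB$. A generic negatively curved metric has no such coincidences, and it is natural to wonder how much geometry they remember; see the survey \cite{anderson}. Say that $m$ \emph{respects} $\equiv_h$ if $l_m(\gamma)=l_m(\gamma')$ whenever $\gamma\equiv_h\gamma'$.

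\begin{qu}\label{qu:main} Which metrics on $S$ respect $\equiv_h$? \end{qu}

The hyperbolic metrics are not the only ones. Let $Flat(S,q)$ be the set of Euclidean cone metrics defined by holomorphic $q$--differentials, and write $\gamma\equiv_q\gamma'$ if the two curves have the same length in all of them. Leininger proved the following.

\begin{thm}\label{thm:leininger}\cite{leininger} If $\gamma\equiv_h\gamma'$, then $i(\alpha,\gamma)=i(\alpha,\gamma')$ for every simple closed curve $\alpha$, and $\gamma\equiv_2\gamma'$. \end{thm}

Bankovic \cite{bankovic} showed that every $\equiv_q$ is non-trivial, but that two distinct curves are $\equiv_q$--equivalent for only finitely many $q$. So $\equiv_h$ implies $\equiv_q$ for at most finitely many $q$.

In this paper we answer Question~\ref{qu:main}. Let $\mathcal{T}(S)$ be Teichm\"uller space and $\mathcal{ML}(S)$ the space of measured laminations. For a measured lamination, or any geodesic current $\mu$, put $l_\mu(\gamma)=i(\mu,\gamma)$.

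\begin{thm}\label{thm:main} Let $m$ be a path metric or a geodesic current on $S$. The following are equivalent.
\begin{enumerate}
\item[(i)] $m$ respects $\equiv_h$.
\item[(ii)] $l_m(w(a,b))=l_m(w(a^{-1},b^{-1}))$ for all $a,b\in\pi_1(S)$ and all words $w$.
\item[(iii)] There is a positive Borel measure $\omega$ on $\mathcal{T}(S)\sqcup\mathcal{ML}(S)$ such that
$$l_m(\gamma)=\int l_X(\gamma)\,d\omega(X)\qquad\text{for every }\gamma\in\mathcal{C}(S).$$
\end{enumerate}
\end{thm}

In other words, the linear equations (ii) cut out, in the space of geodesic currents, exactly the closed convex cone spanned by Thurston's compactification of $\mathcal{T}(S)$. For Riemannian metrics this gives a converse to the theorem of Horowitz and Randol.

\begin{thm}\label{thm:riem} A smooth non-positively curved Riemannian metric on $S$ respects $\equiv_h$ if and only if it has constant curvature. \end{thm}

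It also shows that both halves of Theorem~\ref{thm:leininger} are sharp.

\begin{thm}\label{thm:flat} A metric in $Flat(S,q)$ respects $\equiv_h$ if and only if it belongs to $Flat(S,2)$. In particular, $\equiv_h$ implies $\equiv_q$ if and only if $q\leq 2$. \end{thm}

\begin{cor}\label{cor:curves} Let $\alpha\in\mathcal{C}(S)$. The function $i(\alpha,\cdot)$ is constant on $\equiv_h$--classes if and only if $\alpha$ is a power of a simple closed curve. \end{cor}

The trace identities also produce equal lengths in hyperbolic $3$--manifolds \cite{masters}. Here too the converse holds.

\begin{thm}\label{thm:three} Let $M$ be a closed oriented $3$--manifold with a smooth Riemannian metric $m$ of negative curvature. Then $l_m(w(a,b))=l_m(w(a^{-1},b^{-1}))$ for all $a,b\in\pi_1(M)$ and all words $w$ if and only if $m$ has constant curvature. \end{thm}

The paper is organized as follows. Section~\ref{sec:background} collects facts about geodesic currents and reduces Theorem~\ref{thm:main} to the case of currents. In Section~\ref{sec:widths} we attach to each element of $\pi_1(S)$ a function on the circle at infinity, its width, and show that (ii) makes all widths constant. In Section~\ref{sec:average} we average the widths over the group. This turns the linear identities for a current into a quadratic identity for almost every one of its ergodic components. In Section~\ref{sec:ergodic} we solve the quadratic identity and prove Theorem~\ref{thm:main}. Theorems~\ref{thm:riem} and~\ref{thm:flat} are proved in Section~\ref{sec:metrics}, and Theorem~\ref{thm:three} in Section~\ref{sec:three}.\\

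{\bf Notes}: The closest earlier rigidity result we know is due to Hao \cite{hao}. He showed that a closed \emph{arithmetic} hyperbolic manifold is determined up to scale, among negatively curved metrics, by the list of pairs of curves of equal length. Arithmetic manifolds have very many such pairs, whereas we use only the pairs \eqref{eq:H}, which all hyperbolic metrics share. Bonahon \cite{bonahon} characterized the currents of hyperbolic metrics by a non-linear identity. The recovery of cross ratios from lengths in Lemma~\ref{lem:cross} follows Otal \cite{otal2}. Passing from affine structures on the leaves of a geodesic flow to an invariant projective structure is an idea familiar from the work of Ghys \cite{ghys}. We do not treat Euclidean cone metrics with infinite holonomy beyond Theorem~\ref{thm:main}, nor manifolds of dimension greater than $3$.

\section{Background}
\label{sec:background}

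Fix a hyperbolic metric on $S$. Write $S=\Gamma\backslash\HH$, fix $o\in\HH$, and let $\partial$ be the circle at infinity. Closeness of points of $\HH\cup\partial$ refers to the Euclidean metric on the closed disk. Let $\G$ be the space of oriented geodesics $u=(u^-,u^+)$, that is, of ordered pairs of distinct points of $\partial$.

An element $b\neq1$ of $\Gamma$ has an axis $(b^-,b^+)$ and a translation length $|b|$. Call a point of $\partial$ \emph{free} if no such element fixes it. All but countably many points are free.

We will use two standard facts about a sequence of distinct elements $b_n\in\Gamma$. First, the axes stay in a compact subset of $\G$ if and only if $b_no$ and $b_n^{-1}o$ stay a definite distance apart. In that case $b_n^{\pm}-b_n^{\pm1}o\to0$ and $|b_n|=d_{\HH}(o,b_no)+O(1)$. Second, if $b_n^{-1}o\to x$ and $b_no\to y$, then $b_n\to y$ locally uniformly away from $x$. We then write $b_n\to(x,y)$.

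\subsection{Geodesic currents}

An \emph{oriented current} is a $\Gamma$--invariant Radon measure on $\G$. It is a \emph{(geodesic) current} if it is also invariant under reversing orientations.

For $u\in\G$ and $z\in\HH\cup\partial$, let $\sigma_u(z)$ be $1$, $\frac12$ or $0$ according as $z$ lies to the right of, on, or to the left of the closure of $u$. A current $\mu$ defines a $\Gamma$--invariant pseudo-metric
$$d_\mu(z,z')=\frac12\int|\sigma_u(z)-\sigma_u(z')|\,d\mu(u)$$
on $\HH$. It is additive along geodesics, and $l_\mu(b)=d_\mu(z,bz)$ for $z$ on the axis of $b$.

A point $X\in\mathcal{T}(S)$ determines a homeomorphism $\Phi:\partial\to\R\cup\{\infty\}$ conjugating $\Gamma$ into $PSL_2(\R)$. Its \emph{Liouville current} $L_X$ is the pull-back of $dx\,dy/(x-y)^2$ by $\Phi$. It has full support, and $l_{L_X}=l_X$. Call an oriented current \emph{simple} if no two geodesics in its support cross. The simple currents are the measured laminations. We need the following results of Bonahon.

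\begin{thm}\label{thm:bonahon}\cite{bonahon} For each $\gamma$, the length $l_\mu(\gamma)$ is continuous in $\mu$. A set of currents is relatively compact if the lengths of a finite filling family of curves are bounded on it. Every measured lamination is a limit of multiples of Liouville currents. \end{thm}

The next lemma is well known.

\begin{lem}\label{lem:pencil} Let $\mu$ be an oriented current and $z\in\partial$. The set of geodesics which have $z$ as an endpoint, and which are not axes of elements of $\Gamma$, has measure zero. \end{lem}

\begin{proof} By symmetry we consider geodesics with forward endpoint $z$. Suppose that a compact set $K$ of these contains no axis and has positive measure. Choose $g_n\in\Gamma$ which carry a sequence of points tending to $z$ along a ray into a fixed compact set. The sets $g_nK$ lie in one compact subset of $\G$, and two of them are disjoint when the points $g_nz$ differ. So $g_nz$ takes finitely many values, and hence $z=b^-$ for some $b\ne1$. The sets $b^nK$ then accumulate only on the axis of $b$, and infinitely many of them are pairwise disjoint. This contradicts local finiteness. \end{proof}

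\subsection{Ergodic components}

Oriented currents correspond to finite measures on $T^1S$ invariant under the geodesic flow. Let $\mathcal{E}$ be the set of those corresponding to ergodic probability measures. Every oriented current has an ergodic decomposition
$$\mu=\int_{\mathcal{E}}e\,dP(e),$$
with $P$ finite. By Lemma~\ref{lem:pencil}, an element $e\in\mathcal{E}$ with an atom is carried by the lifts of one oriented closed geodesic. These form a closed discrete subset of $\G$.

A point $t\in\partial$ is \emph{generic} for $e\in\mathcal{E}$ if the rays ending at $t$ equidistribute in $T^1S$ to the measure corresponding to $e$. A point is generic for at most one $e$, which is a Borel function of the point. By Birkhoff's theorem, $u^+$ is generic for $e$ for $e$--almost every $u$.

Parametrize each $u\in\G$ by arc length, starting from the projection of $o$. For $b\in\Gamma$, let $r_u(b)$ be the parameter of the projection of $bo$. If $K\subset\G$ is compact, the number of $b$ with $b^{-1}u\in K$ and $r_u(b)$ in a given unit interval is bounded in terms of $K$. If $u^+$ is generic for $e$, then
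\begin{equation}\label{eq:birkhoff}
\lim_{T\to\infty}\frac1T\sum_{0\leq r_u(b)\leq T}f(b^{-1}u)=\int f\,de\qquad\text{for all }f\in C_c(\G).
\end{equation}
To see this, identify $T^1\HH$ with $\G\times\R$ and choose $\chi\in C_c(\R)$ of integral one. Summing the translates of $f\otimes\chi$ gives a continuous function on $T^1S$ with mean $\int f\,de$. Its integral along $u|_{[0,T]}$ differs from the sum in \eqref{eq:birkhoff} by $O(1)$.

\subsection{Path metrics}

The following proposition is a case of the duality theory of Mart\'inez-Granado and Thurston \cite{mgt}. We include a short proof based on a theorem of de Graaf and Schrijver \cite{graaf}. That theorem says that the edges of an Eulerian graph embedded in $S$ can be partitioned into closed curves $C_1,\ldots,C_k$ with the following property. For every $\gamma$, the least number of crossings of the graph with a representative of $\gamma$ avoiding the vertices is $\sum_ji(C_j,\gamma)$.

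\begin{prop}\label{prop:path} For every path metric $m$ on $S$ there is a current $\mu$ with $l_\mu=l_m$. \end{prop}

\begin{proof} Choose $r>0$ so that loops of length at most $2r$ are inessential. Let $\gamma_1,\ldots,\gamma_n$ be a filling family of curves. Write a shortest representative of each as a concatenation of minimizing arcs of length at most $r$.

We can arrange that the union $G$ of these arcs is a finite graph with minimizing edges. Indeed, to add an arc $\alpha$ to such a graph, follow $\alpha$ until it first meets an edge, follow that edge to the last point of $\alpha$ on it, and repeat with the edges not yet used. The new path is homotopic to $\alpha$ relative to its endpoints and is no longer. It meets the graph in finitely many arcs and points.

The faces of $G$ are disks, and the shortest loop in $G$ representing $\gamma_j$ has length $l_m(\gamma_j)$. Approximate the length of each edge $E$ by a positive rational $k_E/N$. Form the dual graph, taking $2k_E$ parallel copies of the edge dual to $E$. This graph is Eulerian. The theorem just quoted gives a multicurve whose intersection numbers with $\gamma_1,\ldots,\gamma_n$, divided by $2N$, are as close as we like to $l_m(\gamma_1),\ldots,l_m(\gamma_n)$. Now let the family exhaust $\mathcal{C}(S)$ and pass to a limit, using Theorem~\ref{thm:bonahon}. \end{proof}

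\section{Widths}
\label{sec:widths}

Let $\mu$ be a current, $b\in\Gamma\setminus\{1\}$ and $p\in\partial\setminus\{b^\pm\}$. Let
$$B_b(p)=\arc{b^-}{p}\times\arc{bp}{b^+}\subset\G,$$
where the open arcs are taken in the component of $\partial\setminus\{b^\pm\}$ containing $p$. This set is relatively compact. Define the \emph{width} of $b$ at $p$ by
$$W_b(p)=\mu(B_b(p)).$$
Clearly $W_b(bp)=W_b(p)$. By Lemma~\ref{lem:pencil}, the function $W_b$ is continuous at free points. In this section we prove:

\begin{prop}\label{prop:width} If $\mu$ satisfies condition (ii) of Theorem~\ref{thm:main}, then for every $b\neq1$ the function $W_b$ is constant on the set of free points. \end{prop}

We first express the measure of a box in terms of lengths.

\begin{lem}\label{lem:cross} Let $x,x',y',y$ be distinct free points which occur in this order around $\partial$, in either direction. Let $I$ and $J$ be the disjoint open arcs with endpoints $x,x'$ and $y',y$. If $g_n\to(x,y)$ and $h_n\to(x',y')$, then
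$$l_\mu(g_nh_n)-l_\mu(g_n)-l_\mu(h_n)\to2\mu(I\times J).$$ \end{lem}

\begin{proof} We drop the index $n$ and write $d=d_\mu$. The axes of $gh$, $hg$, $g$, $h$ converge to $(x',y)$, $(x,y')$, $(x,y)$, $(x',y')$. Choose points $p,q,r,r'$ on these four axes, respectively, which stay in a fixed ball.

The points $gq$ and $h^{-1}q$ lie on the axis of $gh$ and tend to $y$ and $x'$. So for large $n$ the point $gq$ lies between $p$ and $ghp$, and $l_\mu(gh)=d(p,gq)+d(q,hp)$. Therefore $l_\mu(gh)-l_\mu(g)-l_\mu(h)$ equals
\begin{multline*}
[d(p,gq)-d(r,gq)]+[d(q,g^{-1}r)-d(r,g^{-1}r)]\\
+[d(q,hp)-d(r',hp)]+[d(p,h^{-1}r')-d(r',h^{-1}r')].
\end{multline*}
Each bracket is the integral of a uniformly bounded function supported on the geodesics that meet the fixed ball. The points $gq$, $g^{-1}r$, $hp$, $h^{-1}r'$ tend to $y$, $x$, $y'$, $x'$.

By Lemma~\ref{lem:pencil}, almost every $u$ has no endpoint among these four. Fix such a $u$ and write $\sigma=\sigma_u$. For large $n$ the number $\sigma(p)$ lies between $\sigma(x')$ and $\sigma(y)$, and similarly for $q$, $r$ and $r'$. So the total integrand is eventually
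$$\tfrac12\big(|\sigma(x')-\sigma(y)|+|\sigma(x)-\sigma(y')|-|\sigma(x)-\sigma(y)|-|\sigma(x')-\sigma(y')|\big).$$
As the four values of $\sigma$ are $0$ or $1$, this equals $(\sigma(x)-\sigma(x'))(\sigma(y)-\sigma(y'))$. The latter is $1$ if $u\in(I\times J)\cup(J\times I)$ and $0$ otherwise. The lemma follows by dominated convergence. \end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}] Let $p\ne p'$ be free points. Axes are dense in $\G$, so we can choose $a\in\Gamma$, not commuting with $b$, such that $a^-$ and $a^+$ are as close as we like to $p$ and $p'$. The subgroup $H=\langle a,b\rangle$ has infinite index in $\Gamma$. Hence it is free with basis $a,b$, and it is convex cocompact. Its limit set $\Lambda$ is a Cantor set, which we identify with the Gromov boundary of $H$.

Let $\iota$ be the automorphism of $H$ that inverts $a$ and $b$. By hypothesis it preserves $l_\mu$. It extends to a homeomorphism of $\Lambda$ satisfying $\iota(hz)=\iota(h)\iota(z)$ and $\iota(a^-)=a^+$. For any two distinct points $x,y\in\Lambda$ there are $g_n\in H$ with $g_n\to(x,y)$, and then $\iota(g_n)\to(\iota x,\iota y)$.

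Choose $z\in\Lambda$ close to $a^-$ such that both $z$ and $z'=\iota(z)$ are free. Then $z'$ is close to $a^+$. For $k\geq2$, the map $\iota$ sends the quadruple $(b^{-k}z,z,bz,b^kz)$ to $(b^kz',z',b^{-1}z',b^{-k}z')$. Lemma~\ref{lem:cross} applies to both quadruples. Since $\mu$ is invariant under reversing orientations, it gives
$$\mu\big(\arc{b^{-k}z}{z}\times\arc{bz}{b^kz}\big)=\mu\big(\arc{b^{-k}z'}{b^{-1}z'}\times\arc{z'}{b^kz'}\big).$$
Letting $k\to\infty$ we get $W_b(z)=W_b(b^{-1}z')=W_b(z')$. Finally let $z\to p$ and $z'\to p'$. \end{proof}

\section{Averaging the widths}
\label{sec:average}

For $p\in\partial$ let $\Omega_p=\{(s,t)\in\G\mid s,t\neq p\}$. Let $C_p\subset\G\times\G$ be the open set of pairs $(u,v)$ such that the five points
$$v^-,\ u^-,\ p,\ v^+,\ u^+$$
are distinct and occur in this order around $\partial$, in either direction. Two geodesics cross exactly when they form a pair in $C_p$ for some $p$.

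The map $C_p\to\Omega_p$ given by $(u,v)\mapsto(v^-,u^+)$ pulls compact sets back to relatively compact subsets of $\G\times\G$. For $e\in\mathcal{E}$, let $e_p$ be the image under this map of the restriction of $e\times e$ to $C_p$. It is a Radon measure on $\Omega_p$.

\begin{prop}\label{prop:average} Let $\mu=\int e\,dP(e)$ be a current, $p$ a free point and $\varphi\in C_c(\Omega_p)$. Then
$$\lim_{T\to\infty}\frac1T\sum_{0<|b|\leq T}\varphi(b^-,b^+)\,W_b(p)=\int\Big(\int\varphi\,de_p\Big)dP(e).$$ \end{prop}

The left side is linear in $\mu$, while $e_p$ is quadratic in $e$. The reason is that a geodesic $u$ contributes to $W_b(p)$ when it crosses $b^{-1}u$, and the translates $b^{-1}u$ equidistribute in the ergodic component of $u$.

\begin{proof} Put
$$G_b(u)=\varphi(b^-,b^+)\,\mathbf{1}_{B_b(p)}(u),\qquad F(u,v)=\varphi(v^-,u^+)\,\mathbf{1}_{C_p}(u,v).$$
The function $F$ has compact support. If $\varphi(b^-,b^+)\neq0$, then $b^-$, $b^+$ and $p$ are a definite distance apart. With finitely many exceptions, $bp$ is then close to $b^+$ and $b^{-1}p$ is close to $b^-$. So there is a compact set $K\subset\G$ which contains $u$ and $b^{-1}u$ whenever $G_b(u)\neq0$ or $F(u,b^{-1}u)\neq0$. It follows that the functions
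$$A_T(u)=\frac1T\sum_{0<|b|\leq T}G_b(u),\qquad T\geq1,$$
are supported in $K$ and uniformly bounded. We must find the limit of $\int A_T\,d\mu$.\\

\emph{Claim:} For each $u\in K$, as $T\to\infty$,
$$A_T(u)=\frac1T\sum_{0\leq r_u(b)\leq T}F(u,b^{-1}u)+o(1).$$

\emph{Proof:} We need only consider those $b$ for which $v=b^{-1}u$ lies in $K$. For these, $bo$ is within bounded distance of $u$. If $G_b(u)\neq0$ and $|b|$ is large, then $u^+$ is close to $b^+$ and hence to $bo$. So $r_u(b)>0$ and $r_u(b)=|b|+O(1)$. It is therefore enough to show that $G_b(u)-F(u,v)\to0$ as $r_u(b)\to+\infty$. We may restrict to those $b$ for which one of the two terms is nonzero.

As $r_u(b)\to+\infty$ we have $bo\to u^+$ and $b^{-1}o-v^-\to0$. One of the pairs $(b^-,b^+)$ and $(v^-,u^+)$ lies in the support of $\varphi$. In either case the axes stay in a compact set, and
$$b^+-u^+\to0,\qquad b^--v^-\to0.$$
Since $\varphi$ is uniformly continuous, it remains to check that, for $r_u(b)$ large, $u\in B_b(p)$ if and only if $(u,v)\in C_p$.

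Order each component of $\partial\setminus\{b^\pm\}$ from $b^-$ to $b^+$. If $u\in B_b(p)$, then $v^-<u^-<p<v^+<u^+$ in one component, so $(u,v)\in C_p$. Conversely, if $(u,v)\in C_p$, then $u$ crosses $b^{-1}u$. This forces the endpoints of $u$ and $v$ to lie in one component, with
$$v^-<u^-<v^+<u^+\qquad\text{or}\qquad v^+<u^+<v^-<u^-.$$
The second order is impossible, as $v^-$ is close to $b^-$ and $u^+$ is close to $b^+$. Thus $u^-<p<b^{-1}u^+$, that is, $u\in B_b(p)$. This proves the claim.\\

Now let $e\in\mathcal{E}$. We show that $A_T(u)\to\int F(u,v)\,de(v)$ for $e$--almost every $u$. By the claim, it suffices to extend \eqref{eq:birkhoff} to the bounded, compactly supported function $f=F(u,\cdot)$. This function is continuous except at geodesics with an endpoint in $\{p,u^-,u^+\}$. If $e$ has no atoms, these form a null set by Lemma~\ref{lem:pencil}, so \eqref{eq:birkhoff} holds for $f$. If $e$ has an atom, then it is carried by the closed discrete set $\Gamma u$. On this set $f$ agrees with an element of $C_c(\G)$, and again \eqref{eq:birkhoff} holds.

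By dominated convergence,
$$\int A_T\,d\mu\longrightarrow\int\Big(\iint F(u,v)\,de(u)\,de(v)\Big)dP(e),$$
as required. \end{proof}

\begin{cor}\label{cor:quadratic} Suppose that $\mu=\int e\,dP(e)$ satisfies condition (ii) of Theorem~\ref{thm:main}, and let $p,p'$ be free points. Then $e_p=e_{p'}$ on $\Omega_p\cap\Omega_{p'}$ for $P$--almost every $e$. \end{cor}

\begin{proof} By Propositions~\ref{prop:width} and~\ref{prop:average}, the measures $\int e_p\,dP$ and $\int e_{p'}\,dP$ are locally finite and equal on $\Omega_p\cap\Omega_{p'}$. The measures $e_p$ and $e_{p'}$ are concentrated on the pairs $(s,t)$ with $t$ generic for $e$. Given a Borel set $\mathcal{A}\subset\mathcal{E}$, restrict to the pairs with $t$ generic for some element of $\mathcal{A}$. This gives
$$\int_{\mathcal{A}}e_p\,dP=\int_{\mathcal{A}}e_{p'}\,dP.$$
As $\mathcal{A}$ is arbitrary, $\int\varphi\,de_p=\int\varphi\,de_{p'}$ almost everywhere, for each test function $\varphi$. Countably many test functions determine a Radon measure, so the corollary follows. \end{proof}

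\section{The ergodic solutions}
\label{sec:ergodic}

Fix a countable dense set $D\subset\partial$ of free points. In this section we prove:

\begin{thm}\label{thm:ergodic} Let $e\in\mathcal{E}$, and suppose that $e_p=e_{p'}$ on $\Omega_p\cap\Omega_{p'}$ for all $p,p'\in D$. Then either $e$ is simple, or $e$ is a multiple of $L_X$ for some $X\in\mathcal{T}(S)$. \end{thm}

The idea is as follows. The conditional measure of $e$ on the geodesics ending at $t$ gives a real coordinate on $\partial\setminus\{t\}$, well defined up to affine maps. The same is true for the geodesics starting at $s$. The hypothesis says that the product of two such coordinates, suitably normalized, is constant. If the constant is zero there are no crossings. Otherwise the two coordinates differ by a M\"obius transformation.

\begin{proof} Assume that $e$ is not simple. Multiply $e$ by a positive continuous function to make it finite, and let $\alpha^-$ and $\alpha^+$ be the two marginals of the result. We can then disintegrate $e$ in two ways,
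$$e=\int\nu^+_t\times\delta_t\;d\alpha^+(t)=\int\delta_s\times\nu^-_s\;d\alpha^-(s),$$
where $\nu_t^+$ and $\nu_s^-$ are Radon measures on $\partial\setminus\{t\}$ and $\partial\setminus\{s\}$. By Lemma~\ref{lem:pencil} we have $\alpha^\pm(D)=0$, and almost all the conditional measures vanish on $D$.\\

\emph{Step 1: The functional equation.} By its definition, $e_p$ has density
$$\nu_t^+(\arc{s}{p})\cdot\nu_s^-(\arc{p}{t})$$
with respect to $\alpha^-\times\alpha^+$. Here the arcs are taken in the component of $\partial\setminus\{s,t\}$ containing $p$. By hypothesis, for almost every $(s,t)\in\G$ this number is the same for all $p\in D$. Call it $\kappa(s,t)$. Since $e$ is not simple, $C_p$ meets the support of $e\times e$ for some $p\in D$. So $\kappa>0$ on a set of positive measure.

If $e$ had an atom, almost every $\nu_t^+$ would be a point mass. Taking $p$ close to $s$ would then give $\kappa=0$. So $e$ has no atoms. By Lemma~\ref{lem:pencil}, neither do $\alpha^-$ and $\alpha^+$.

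Let $\Phi_t:\partial\setminus\{t\}\to\R$ and $\Psi_s:\partial\setminus\{s\}\to\R$ be distribution functions of $\nu_t^+$ and $\nu_s^-$, nondecreasing in the counterclockwise direction. For almost every $(s,t)$, the function $\Phi_t$ is continuous at $s$, the function $\Psi_s$ is continuous at $t$, and
\begin{equation}\label{eq:functional}
\big(\Phi_t(p)-\Phi_t(s)\big)\big(\Psi_s(t)-\Psi_s(p)\big)=\kappa(s,t)\qquad\text{for all }p\in D.
\end{equation}
Call such pairs \emph{typical}, and let $Z$ be the set of typical pairs with $\kappa>0$.\\

\emph{Step 2: A projective coordinate.} Choose $t_0$ such that $Z_0=\{s\mid(s,t_0)\in Z\}$ has positive $\alpha^-$--measure, and put $\Phi=\Phi_{t_0}$. If $\Phi$ had a jump at $z$, then by \eqref{eq:functional} so would $\Psi_s$ for every $s\in Z_0$. The geodesics ending at $z$ would then have positive measure, which is impossible. So $\Phi$ is continuous.

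Equation \eqref{eq:functional} also shows that $|\Phi(p)|\to\infty$ as $p\to t_0$ from either side. Thus $\Phi$ extends to a continuous monotone map $\partial\to\R\cup\{\infty\}$ of degree one. Write $\Phi=\tan\theta$ with $\theta:\partial\to\R/\pi\mathbb{Z}$. Let $\lambda$ be the non-atomic measure $d\theta$ on $\partial$, and put
$$\rho(s,t)=\sin^{-2}(\theta(s)-\theta(t)),\qquad L_\Phi=\rho\cdot(\lambda\times\lambda).$$
So $L_\Phi$ is the pull-back of $dx\,dy/(x-y)^2$ by $\Phi$.

Let $E^+$ be the set of $t$ such that $\Phi_t=M\circ\Phi$ for some $M\in PSL_2(\R)$. Define $E^-$ in the same way using $\Psi_s$. Since $\Phi$ is onto and $\Phi_t$ is finite away from $t$, the pole of $M$ is $\Phi(t)$. Hence there are positive functions $f$ and $g$ with
\begin{equation}\label{eq:good}
\nu_s^-=f(s)\rho(s,\cdot)\lambda\quad(s\in E^-),\qquad\nu_t^+=g(t)\rho(\cdot,t)\lambda\quad(t\in E^+).
\end{equation}
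If $(s,t)\in Z$, then by \eqref{eq:functional} the monotone functions $\Phi_t$ and $\Psi_s$ differ on $D$ by an element of $PSL_2(\R)$. Therefore
\begin{equation}\label{eq:transfer}
s\in E^-\iff t\in E^+\qquad\text{for }(s,t)\in Z.
\end{equation}
In particular $Z_0\subset E^-$, so $\alpha^-(E^-)>0$.\\

\emph{Step 3: $e\geq cL_\Phi$ for some $c>0$.} By \eqref{eq:good}, the restriction of $e$ to $E^-\times\partial$ is $f(s)\rho(s,t)\,d\alpha^-(s)\,d\lambda(t)$. It follows that $\lambda$ is absolutely continuous with respect to $\alpha^+$. It also follows that, for $\lambda$--almost every $t$, the measures $\nu_t^+$ and $\alpha^-$ are equivalent on $E^-$.

As $\alpha^-$ has no atoms, almost every $s\in E^-$ has the property that each counterclockwise arc starting at $s$ meets $E^-$ in positive $\alpha^-$--measure. For $\lambda$--almost every $t$ we can choose such an $s$ with $(s,t)$ typical. Let $p\in D$ tend to $s$ from the counterclockwise side. Then $\nu_t^+(\arc{s}{p})>0$, and $\nu_s^-(\arc{p}{t})\to\infty$ because $\Psi_s$ has a pole at $s$. So $(s,t)\in Z$, and $t\in E^+$ by \eqref{eq:transfer}.

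Thus $E^+$ has full $\lambda$--measure, and in particular $\alpha^+(E^+)>0$. The same argument with the two endpoints exchanged shows that $E^-$ has full $\lambda$--measure. On $E^-\times E^+$, the two formulas \eqref{eq:good} give
$$\rho^{-1}e=(f\alpha^-)\times\lambda=\lambda\times(g\alpha^+).$$
So $f\alpha^-=c\lambda$ on $E^-$ for a constant $c>0$, and $e=cL_\Phi$ on $E^-\times E^+$. This set carries $L_\Phi$, and hence $e\geq cL_\Phi$.\\

\emph{Step 4: $\Phi$ is a homeomorphism.} Otherwise some fiber of $\Phi$ is an arc with distinct endpoints. Let $I$ and $J$ be short closed arcs adjoining it on its two sides. Then $I\times J$ is a compact subset of $\G$. But $\Phi(I)$ and $\Phi(J)$ are nondegenerate arcs with a common endpoint, so $L_\Phi(I\times J)=\infty$. This contradicts Step~3, since $e$ is locally finite.\\

\emph{Step 5: $\Phi$ conjugates $\Gamma$ into $PSL_2(\R)$.} Let $b\in\Gamma$. Since $e$ is invariant, $b$ preserves the measure class of $\alpha^+$, and $\nu^+_{bt}$ is proportional to $b_*\nu_t^+$ for almost every $t$. So for $t$ in a set of positive $\alpha^+$--measure, $\Phi_t$ is a M\"obius function of $\Phi\circ b^{-1}$.

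Choose a typical pair $(s,t)$ with such a $t$ and with $s\in E^-$. By Step~4, both $\Phi_t$ and $\Psi_s$ are strictly monotone, so $\kappa(s,t)>0$. Now \eqref{eq:functional} shows that $\Phi\circ b^{-1}\circ\Phi^{-1}\in PSL_2(\R)$.

The resulting representation is faithful and discrete, because its action on the circle is topologically conjugate to that of $\Gamma$. It defines a point $X\in\mathcal{T}(S)$ with $L_X=L_\Phi$. Since $e$ is ergodic and dominates the invariant measure $cL_X$, it is a multiple of $L_X$. \end{proof}

Combining Corollary~\ref{cor:quadratic} and Theorem~\ref{thm:ergodic}, we obtain:

\begin{cor}\label{cor:components} If a current satisfies condition (ii) of Theorem~\ref{thm:main}, then almost every one of its ergodic components is simple or is a multiple of a Liouville current $L_X$. \end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:main}] By Proposition~\ref{prop:path} we may assume that $m$ is a current $\mu$. By \eqref{eq:H}, (i) implies (ii). Hyperbolic metrics respect $\equiv_h$ by definition, and measured laminations do by Theorem~\ref{thm:bonahon}. So (iii) implies (i).

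Assume (ii), and let $\bar e$ denote $e$ with all orientations reversed. Then
$$\mu=\int\tfrac12(e+\bar e)\,dP(e).$$
By Corollary~\ref{cor:components}, almost every integrand is a measured lamination or a multiple of a Liouville current. Each length $l_\mu(\gamma)$ is the integral against $\mu$ of a fixed nonnegative function on $\G$. So (iii) follows from Fubini's theorem. \end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}] The ergodic components of the current of $\alpha$ are carried by the lifts of its geodesic, with one or the other orientation. They are not multiples of Liouville currents. They are simple exactly when $\alpha$ is a power of a simple closed curve. Now apply Corollary~\ref{cor:components} and Theorem~\ref{thm:leininger}. \end{proof}

\section{Riemannian metrics and $q$--differential metrics}
\label{sec:metrics}

Let $m$ be a non-positively curved Riemannian metric, or a metric in $Flat(S,q)$. The complete geodesics of the universal cover which meet no cone point carry the Liouville measure. Its image under the endpoint map, suitably normalized, is a current $\mu_m$ with $l_{\mu_m}=l_m$. See \cite{otal1,cff} for the first case and \cite{bl} for the second.

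In the Riemannian case, call a geodesic \emph{flat} if the curvature vanishes identically along it, and \emph{regular} otherwise. We use two known results. By Pesin \cite{pesin}, the geodesic flow is ergodic for the restriction of the Liouville measure to the regular geodesics. By Croke \cite{croke} (see also \cite{otal1}), two non-positively curved Riemannian metrics on $S$ with the same marked length spectrum are isometric.

\begin{proof}[Proof of Theorem~\ref{thm:riem}] A metric of constant curvature is a multiple of a hyperbolic metric, so it respects $\equiv_h$. Conversely, suppose that $m$ respects $\equiv_h$. Let $\mu_{reg}\leq\mu_m$ be the part of the current coming from regular geodesics. It is ergodic. It is not simple, since all geodesics through a point of negative curvature are in its support. By Corollary~\ref{cor:components}, $\mu_{reg}=cL_X$ for some $c>0$ and $X\in\mathcal{T}(S)$.

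We claim that there is no flat geodesic. Suppose that there is one. In the universal cover, choose a point of negative curvature and a ray $z(t)$ from that point asymptotic to the flat geodesic. The distance between the two is convex and bounded, so it converges as $t\to\infty$. Hence any limit of translates of this pair, based at points going out along the ray, is a pair of parallel geodesics, one of which is flat. The two either coincide or bound a flat strip, so both are flat. Thus the curvature at $z(t)$ tends to $0$.

Fix $\epsilon>0$. Outside a compact piece, the ray has a neighborhood of definite width on which the curvature is at least $-\epsilon^2$. Along geodesics in this neighborhood, the quantity $|J'|^2+\epsilon^2|J|^2$ for a Jacobi field $J$ grows at most like $e^{2\epsilon t}$. So there is $\delta>0$ such that, for all $T$, every unit vector within $\delta e^{-\epsilon T}$ of $z'(0)$ defines a geodesic passing within distance $1$ of $z(0)$ and $z(T)$. For small $\delta$ these geodesics are regular. They have $\mu_{reg}$--measure at least a constant times $e^{-3\epsilon T}$.

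On the other hand, the lifts of $m$ and $X$ are quasi-isometric. The corresponding $X$--geodesics therefore pass within a bounded distance of two points at distance at least $T/C$, where $C$ does not depend on $\epsilon$. Their $L_X$--measure is $O(e^{-T/C})$. This is a contradiction when $3\epsilon<1/C$, and the claim follows.

Therefore $\mu_m=cL_X$ and $l_m=c\,l_X$. By Croke's theorem, $m$ is isometric to a multiple of $X$. \end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}] Metrics in $Flat(S,2)$ respect $\equiv_h$ by Theorem~\ref{thm:leininger}. Suppose that $m\in Flat(S,q)$ respects $\equiv_h$.

In the universal cover, take a geodesic through a cone point which makes an angle greater than $\pi$ there on both sides. It bounds no flat strip, so it is the only geodesic with its endpoints. It is not a limit of geodesics avoiding the cone points, because such a limit makes angle $\pi$ on one side. So $\mu_m$ does not have full support. By Corollary~\ref{cor:components}, almost all its ergodic components are simple. Lifts which meet transversely have linked endpoints, so almost every geodesic of $m$ has no transverse self-intersection.

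Let $n$ be the order of the holonomy group of $m$, and suppose that $n\geq3$. There is a connected $n$--fold cyclic branched cover of $S$ which is a translation surface, with a deck transformation rotating directions by $2\pi/n$. In all but countably many directions, every trajectory on this cover which avoids the cone points is dense \cite{mt}. The projection of such a trajectory passes arbitrarily close to a given regular point of $S$ in two directions differing by $2\pi/n$. So it crosses itself transversely. This applies to almost every geodesic, a contradiction. Hence $n\leq2$, that is, $m\in Flat(S,2)$.

For the last statement, note that $Flat(S,1)\subset Flat(S,2)$. For $q\geq3$, a $q$--differential with a simple zero has a cone angle $2\pi+2\pi/q$. This is not a multiple of $\pi$, so its metric is not in $Flat(S,2)$. \end{proof}

\section{Three--manifolds}
\label{sec:three}

In this section $M$ is a closed oriented negatively curved $3$--manifold, $\Gamma=\pi_1(M)$, and $\partial$ is the $2$--sphere at infinity of its universal cover. Lengths no longer come from a current. However, the argument of Section~\ref{sec:widths} survives, with the cross ratio
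$$\beta(x,x';y,y')=\lim\big(d(x',y)+d(x,y')-d(x,y)-d(x',y')\big)$$
in place of the measure of a box. The limit is taken over interior points tending to four distinct points of $\partial$.

We recall two standard properties of this continuous function; see \cite{otal2}. First, if $g_n\to(x,y)$ and $h_n\to(x',y')$, then
$$l_m(g_nh_n)-l_m(g_n)-l_m(h_n)\to\beta(x,x';y,y').$$
(This also follows from the decomposition into four brackets in the proof of Lemma~\ref{lem:cross}, since each bracket converges to a Busemann function.) Second, start from a unit vector on the geodesic $(x,y)$. One can reach the geodesic $(x',y')$ by moving along a strong unstable leaf and then a strong stable leaf, or in the opposite order. The two endpoints differ by the geodesic flow for time $\beta(x,x';y,y')$, up to a fixed sign.

We also use a theorem of Butler.

\begin{thm}\label{thm:butler}\cite{butler} Let $M$ be a closed negatively curved manifold of dimension at least $3$. Suppose that, for every periodic orbit of the geodesic flow, all eigenvalues of the return map on the unstable space have the same modulus. Then $M$ has constant curvature. \end{thm}

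\begin{proof}[Proof of Theorem~\ref{thm:three}] In constant curvature $\Gamma\subset PSL_2(\mathbb{C})$, and lengths are determined by traces. So the identities hold.

Conversely, assume the identities. Fix $b\neq1$, and for $p\in\partial\setminus\{b^\pm\}$ put $W_b(p)=\beta(b^-,p;b^+,bp)$. Let $a$ be an element not commuting with $b$. After replacing $a$ by a high power, the group $\langle a,b\rangle$ is free and quasiconvex, by ping-pong. As in Proposition~\ref{prop:width}, the automorphism inverting $a$ and $b$ extends to the limit set and preserves $\beta$ there. Therefore
$$W_b(a^-)=\beta(b^+,a^+;b^-,b^{-1}a^+)=W_b(b^{-1}a^+)=W_b(a^+).$$
Since axes are dense, $W_b$ is constant. Applying this to $b^{2N}$, we see that for each $N\geq1$ the number
$$\Delta_N=\beta(b^-,b^{-N}p;\,b^+,b^Np)$$
does not depend on $p$.

Let $v$ be a unit vector on the axis of $b$, pointing to $b^+$. Let $f$ be the geodesic flow for time $l_m(b)$ followed by $b^{-1}$, so that $f(v)=v$. Let $\vartheta$ be the contact form. The form $d\vartheta$ is invariant under $f$, vanishes on the stable and unstable planes $E^s$ and $E^u$ at $v$, and pairs them perfectly. So $Df|_{E^s}$ and $Df^{-1}|_{E^u}$ are adjoint, and they have the same eigenvalues $\tau,\tau'$. By Theorem~\ref{thm:butler}, it suffices to show that $|\tau|=|\tau'|$. Suppose instead that $|\tau'|<|\tau|<1$. Then $\tau$ is real, and its eigenvectors $e^s\in E^s$ and $e^u\in E^u$ can be normalized so that $d\vartheta(e^s,e^u)=1$.

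The backward endpoint identifies the strong stable leaf of $v$ with $\partial\setminus\{b^+\}$, and $f$ acts on this leaf as $b^{-1}$. Let $s_N$ be the point of the leaf corresponding to $b^{-N}p$. Similarly, let $u_N$ be the point of the strong unstable leaf with forward endpoint $b^Np$. Thus $s_N=f^Ns_0$ and $u_N=f^{-N}u_0$. In a chart centered at $v$ we have
\begin{equation}\label{eq:koenigs}
\tau^{-N}s_N\to\xi(p)\,e^s,\qquad\tau^{-N}u_N\to\eta(p)\,e^u
\end{equation}
for certain functions $\xi$ and $\eta$.

Indeed, take coordinates on the stable leaf which diagonalize $Df$ at $v$. The maps $f^N$ are $O((|\tau|+\epsilon)^N)$ in the $C^1$ norm on compact sets. So the nonlinear terms at step $N$ are $O((|\tau|+\epsilon)^{2N})$, and we may take $(|\tau|+\epsilon)^2<|\tau|$. Hence the $\tau'$--coordinate of $\tau^{-N}f^N$ tends to $0$. The $\tau$--coordinate converges in $C^1$ to a function $\xi$ with $\xi(v)=0$, $d\xi(v)\neq0$ and $\xi\circ f=\tau\xi$. The last equation shows that $d\xi$ never vanishes. So the zero set of $\xi$ is a one-dimensional submanifold of the leaf containing $v$. The same holds for $\eta$ on the unstable leaf.

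Consider the two paths from $v$ to the geodesic $(b^{-N}p,b^Np)$ along strong leaves, one through $s_N$ and one through $u_N$. Close them up with a segment of the flow. The form $\vartheta$ vanishes on the strong leaves, so its integral over this loop is $\pm\Delta_N$. By the local product structure, the loop can be chosen to have length $O(|\tau|^N)$.

Rescale the loop by $\tau^{-N}$. The stable and unstable distributions are continuous, so every subsequential limit is a loop whose sides lie alternately in planes parallel to $E^s$ and $E^u$. By \eqref{eq:koenigs}, its vertices are those of the parallelogram spanned by $\xi(p)e^s$ and $\eta(p)e^u$. Stokes' theorem now gives
$$\tau^{-2N}\Delta_N\to\pm\,\xi(p)\eta(p),$$
with a sign independent of $p$ (compare \cite[Appendix B]{liverani}).

So $\xi\eta$ is constant on $\partial\setminus\{b^\pm\}$. Since $\xi$ vanishes on a curve, the constant is zero. Then $\partial\setminus\{b^\pm\}$ is the union of the zero sets of $\xi$ and $\eta$. Both are closed and nowhere dense, which is a contradiction. \end{proof}

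\begin{thebibliography}{99}

\bibitem{anderson} J.~W. Anderson, \emph{Variations on a theme of Horowitz}, Kleinian groups and hyperbolic 3-manifolds (Warwick, 2001), London Math. Soc. Lecture Note Ser., vol. 299, Cambridge Univ. Press, 2003, pp.~307--341.

\bibitem{bankovic} A. Bankovic, \emph{Horowitz--Randol pairs of curves in $q$-differential metrics}, arXiv:1210.0518.

\bibitem{bl} A. Bankovic and C.~J. Leininger, \emph{Marked-length-spectral rigidity for flat metrics}, Trans. Amer. Math. Soc. \textbf{370} (2018), 1867--1884.

\bibitem{bonahon} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. \textbf{92} (1988), 139--162.

\bibitem{butler} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. \textbf{109} (2018), 39--79.

\bibitem{croke} C.~B. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. \textbf{65} (1990), 150--169.

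\bibitem{cff} C. Croke, A. Fathi, and J. Feldman, \emph{The marked length-spectrum of a surface of nonpositive curvature}, Topology \textbf{31} (1992), 847--855.

\bibitem{ghys} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 251--270.

\bibitem{graaf} M. de Graaf and A. Schrijver, \emph{Decomposition of graphs on surfaces}, J. Combin. Theory Ser. B \textbf{70} (1997), 157--165.

\bibitem{hao} Y. Hao, \emph{Marked length pattern rigidity for arithmetic manifolds}, preprint, 2022.

\bibitem{horowitz} R.~D. Horowitz, \emph{Characters of free groups represented in the two-dimensional special linear group}, Comm. Pure Appl. Math. \textbf{25} (1972), 635--649.

\bibitem{leininger} C.~J. Leininger, \emph{Equivalent curves in surfaces}, Geom. Dedicata \textbf{102} (2003), 151--177.

\bibitem{liverani} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. (2) \textbf{159} (2004), 1275--1312.

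\bibitem{mgt} D. Mart\'inez-Granado and D.~P. Thurston, \emph{The intersection dual of geodesic currents}, preprint.

\bibitem{masters} J.~D. Masters, \emph{Length multiplicities of hyperbolic 3-manifolds}, Israel J. Math. \textbf{119} (2000), 9--28.

\bibitem{mt} H. Masur and S. Tabachnikov, \emph{Rational billiards and flat structures}, Handbook of dynamical systems, vol.~1A, North-Holland, 2002, pp.~1015--1089.

\bibitem{otal1} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. (2) \textbf{131} (1990), 151--162.

\bibitem{otal2} J.-P. Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana \textbf{8} (1992), 441--456.

\bibitem{pesin} Ya.~B. Pesin, \emph{Geodesic flows on closed Riemannian manifolds without focal points}, Math. USSR Izv. \textbf{11} (1977), 1195--1228.

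\bibitem{randol} B. Randol, \emph{The length spectrum of a Riemann surface is always of unbounded multiplicity}, Proc. Amer. Math. Soc. \textbf{78} (1980), 455--456.

\end{thebibliography}

\end{document}
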